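\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25truemm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}

\title{Stable rationality of cyclic covers in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

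\begin{document}

\begin{abstract}
Very general hypersurfaces of degree at least four have recently been shown to be stably irrational in every dimension. For cyclic covers of projective space, the known results require the degree of the branch divisor to grow with the dimension.

We remove this requirement. A cyclic cover of $\PP^n_\C$ branched along a very general hypersurface of degree $d\geq5$ is neither ruled nor retract rational, for every $n\geq 3$ and every covering degree. The same holds for cyclic quartics of dimension at least five, and over an arbitrary projective base. The proof degenerates the cover to a fibration over a curve of positive genus and applies Smith theory to a cyclic $2$-group acting on the fibre.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The rationality problem for cyclic covers}
Hypersurfaces and cyclic covers of projective space are two classical test cases for the rationality problem. For hypersurfaces, the dependence on the dimension was removed by Hotchkiss in degree at least five, and by B\"ohning, von Bothmer, Pirutka and Zhang in degree four.

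\begin{proposition}[\cite{Hot26,BBPZ26}]\label{prop: hypersurfaces}
A very general complex hypersurface of degree $d\geq 4$ and positive dimension has no decomposition of the diagonal. In particular, it is not retract rational.
\end{proposition}

Let $m\geq2$ divide $d$. The cyclic cover of $\PP^n_\C$ of type $(m,d)$ defined by a form $f$ of degree $d$ is
\[
X=\{w^m=f(z_0,\ldots,z_n)\}\subset\PP(1,\ldots,1,d/m).
\]
Proposition \ref{prop: hypersurfaces} does not apply to it. Even when $m=d$, these covers are very special hypersurfaces, and irrationality of a very general member of a family says nothing about a proper subfamily. To our knowledge, stable irrationality has so far been established only in finitely many dimensions for each type. Our main result is the following.

\begin{theorem}[See Theorem \ref{thm: covers}]\label{thm: main}
Let $X$ be a very general cyclic cover of $\PP^n_\C$ of type $(m,d)$. Assume that $d\geq5$ and $n\geq3$, or that $m=d=4$ and $n\geq 5$. Then $X$ is not ruled, not retract rational, and not stably birational to any variety of smaller dimension.
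\end{theorem}

The types not mentioned in the theorem are $(2,2)$, $(2,4)$ and $(3,3)$. Thus, for $n\geq5$, it settles the problem for all cyclic covers other than quadrics, which are rational, and del Pezzo manifolds of degree two and three. It also gives a statement about ruledness for hypersurfaces.

\begin{corollary}[See Corollary \ref{cor: hypersurfaces}]
A very general complex hypersurface of degree $d$ and dimension $n$ is not ruled if $d\geq5$ and $n\geq3$, or if $d=4$ and $n\geq5$.
\end{corollary}

The range obtained in \cite{Fia26} is $d\geq2\lceil (n+2)/3\rceil$.

\subsection{The difficulty of the specialization method}
A proof by specialization has to accomplish three things.
\begin{itemize}
\item[1.] It needs an obstruction on a special fibre of large dimension and bounded degree.
\item[2.] It must realize that fibre inside the given family.
\item[3.] It must control the singularities and the other components of the degeneration.
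\end{itemize}
In \cite{Hot26,BBPZ26}, the special fibre is a quadric bundle with a nonzero unramified cohomology class, and Schreieder's method \cite{Sch19} handles the third point. The equation of a cyclic cover is more constrained: the variable $w$ may occur only in the monomial $w^m$. We use an obstruction that is built on this monomial.

\subsection{The significance of this paper}
The proof has three parts.
\begin{itemize}
\item[I.] We call a variety \emph{$R$-incompressible} if its generic point is $R$-equivalent only to dominant rational self-maps. This property passes from one reduced component of a degeneration to the geometric generic fibre, with no condition on the rest of the degeneration (Proposition \ref{prop: specialization}).
\item[II.] We show that the diagonal of the hypersurface
\[
w^m+y^a+tx_2^2+x_2x_3^2+\cdots+x_{r-1}x_r^2=1
\]
over $\C((t))$ cannot be decomposed (Proposition \ref{prop: twisted}). Here $a$ is $2$ or $3$. This hypersurface is a twist by a cyclic group of order $2^{r-1}$. The subgroups of that group fix a complete flag of subvarieties, and an invariant decomposition would descend along the flag to a curve of positive genus.
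\item[III.] We degenerate a cyclic cover to a fibration in such hypersurfaces over a curve of positive genus (Theorem \ref{thm: criterion}). Rational curves cannot move in the base, so the obstruction on the fibre is inherited by the total space.
\end{itemize}
We point out two limitations.
\begin{itemize}
\item We do not settle the types $(2,4)$ and $(3,3)$ over $\PP^n$, or the cyclic quartic fourfold.
\item The last step uses $R$-equivalence in an essential way. We do not prove that the covers have no decomposition of the diagonal.
\end{itemize}

\subsection{Previous results on cyclic covers}
We list the closest results for very general covers of $\PP^n_\C$.
\begin{itemize}
\item Koll\'ar proved non-ruledness for covers of prime degree with $d$ large relative to $n$, by reduction to positive characteristic \cite{Kol95}.
\item Quartic double solids \cite{Voi15}, sextic double solids \cite{Bea16} and quartic double fourfolds \cite{HPT19} are not stably rational.
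\item Covers with $n\geq3$ and $d\geq n+1$ are not stably rational. This is due to Colliot-Th\'el\`ene and Pirutka for Fano covers of prime degree \cite{CTP16b}, and to Okada in general \cite{Oka19}. It includes cyclic quartic threefolds.
\item Schreieder obtained bounds on $d$ that are logarithmic in $n$, for double covers in \cite{Sch19} and for cyclic covers in \cite{Sch21}.
\end{itemize}

\subsection{Outline of the paper}
Section 2 fixes notation. Sections 3, 4 and 5 carry out parts I, II and III, respectively. Section 6 applies the resulting criterion to cyclic covers. Section 7 contains two standard lemmas.

\subsection{Relationship with earlier methods}
Specialization of $R$-equivalence is due to Koll\'ar \cite{Kol04} and Madore; see \cite{CT18}. It was used for the rationality problem in \cite{CTP16a}. Degenerations to initial forms are the tool of \cite{NO22}, and we take from \cite{BBPZ26} the idea of weighting nonlinear coordinates normal to a subvariety.

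The descent in Section 4 is a form of Smith theory \cite{Bre72}, close to localization in equivariant intersection theory \cite{EG98}. For an involution of a surface, it corresponds to the obstruction from a fixed curve of positive genus in \cite{BP13}. Stably irrational cubics over iterated Laurent series fields appear in \cite{CL17}.

\section{Notation}
\begin{itemize}
\item A variety is an integral separated scheme of finite type over a field.
\item For a variety $V$ over $F$, we write $\eta_V\in V(F(V))$ for the tautological point. A point of $V$ with values in a field is \textbf{dominant} if its image is the generic point.
\item Let $V$ be a proper $F$-scheme and $L/F$ an extension. A \textbf{link} from $x\in V(L)$ to $x'\in V(L)$ is an $F$-morphism $\varphi\colon\PP^1_L\to V$ with $\varphi(0)=x$ and $\varphi(\infty)=x'$. Two points are \textbf{$R$-equivalent} if they are joined by a finite sequence of links.
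\item $V$ is a \textbf{rational retract} of $V'$ if there are rational maps $V\dashrightarrow V'\dashrightarrow V$ whose composition is defined and is the identity. It is \textbf{retract rational} if one can take for $V'$ a projective space.
\item A cycle on $V\times V$ is \textbf{degenerate} if it is supported on $(D\times V)\cup(V\times D)$ for a closed subset $D\subsetneq V$. The diagonal is denoted by $\Delta_V$.
\item Homology and cohomology have coefficients in $\FF_2$. A $k$-cycle $W$ on a complex variety $M$ has a Borel--Moore class $[W]$, which depends only on its rational equivalence class \cite[\S19.1]{Ful98}. Its pairing with $\gamma\in H^{2k}_c(M)$ is written $\langle W,\gamma\rangle$.
\item We fix $m\geq2$. We put $a=2$ if $m\geq3$, and $a=3$ if $m=2$. In both cases the curve $w^m+y^a=1$ has positive genus.
\end{itemize}

\section{$R$-incompressible varieties}

\subsection{Definition and basic properties}

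\begin{definition}
A proper variety $V$ over a field $F$ is \textbf{$R$-incompressible} if every point of $V(F(V))$ that is $R$-equivalent to $\eta_V$ is dominant.
\end{definition}

\begin{proposition}\label{prop: basic}
Let $V$ be a proper variety over $F$.
\begin{itemize}
\item[(a)] Whether $V$ is $R$-incompressible depends only on the extension $F(V)/F$.
\item[(b)] Suppose that $F=\C$ and $V$ is $R$-incompressible. If $V$ is a rational retract of $W\times\PP^e$, then $\dim W\geq\dim V$. Hence, if $\dim V>0$, then $V$ is not ruled, not retract rational, and not stably birational to a variety of smaller dimension.
\item[(c)] Suppose that $F=\C$ and $V\to\Gamma$ is a surjective morphism to a smooth projective curve of positive genus. If the generic fibre is $R$-incompressible over $\C(\Gamma)$, then $V$ is $R$-incompressible.
\item[(d)] Suppose that $V$ is not $R$-incompressible, and let $U\subset V$ be a dense open subset. Then $\Delta_U$ is rationally equivalent on $U\times U$ to a degenerate cycle.
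\end{itemize}
\end{proposition}

\begin{proof}
Put $L=F(V)$.
\begin{itemize}
\item[(a)] Let $V'$ be an $R$-incompressible proper model of $L$, and identify the dominant points of $V(L)$ and $V'(L)$. Let $x$ be dominant and $R$-equivalent to $\eta_{V'}$ on $V'$, and let $\varphi$ be a link on $V$ that starts at $x$. The generic point of $\PP^1_L$ maps to the generic point of $V$. By properness, $\varphi$ induces a link $\varphi'$ on $V'$, which also starts at $x$. Then $\varphi'(\infty)$ is dominant. It lies in a common open subset of $V$ and $V'$, so it equals $\varphi(\infty)$. Induction on the number of links proves the claim.

\item[(b)] Let $i\colon V\dashrightarrow W\times\A^e$ and $\rho\colon W\times\A^e\dashrightarrow V$ be the two maps, for a suitable chart of $\PP^e$. Write $i(\eta_V)=(p,b)$. The domain of $\rho$ meets $\{p\}\times\A^e_L$ in a nonempty open set, which contains a point $(p,b')$ with $b'\in\C^e$. The line through $b$ and $b'$ gives a link from $\eta_V$ to $\rho(p,b')$, so the latter point is dominant. It is defined over the residue field of the image of $p$, whose transcendence degree is at most $\dim W$.

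\item[(c)] Every $L$-morphism $\PP^1_L\to\Gamma_L$ is constant. So any sequence of links starting at $\eta_V$ stays in the fibre over the image of $\eta_V$ in $\Gamma(L)$. It is therefore a sequence of links on the generic fibre, and its end point is dominant.

\item[(d)] Let $x$ be a nondominant point that is $R$-equivalent to $\eta_V$. Then $[\eta_V]=[x]$ in $\CH_0(V_L)$. Spread out this relation and use the localization sequence. We find that $\Delta_V$ is rationally equivalent to the closure of the graph of $x$ plus a cycle on $D\times V$, with $D\subsetneq V$ closed. This sum is degenerate. Now restrict to $U\times U$. \qedhere
\end{itemize}
\end{proof}

\subsection{Specialization}
We use the following result.

\begin{proposition}[{\cite[Th\'eor\`eme 6.1]{CT18}; see also \cite{Kol04}}]\label{prop: R}
Let $A$ be an excellent discrete valuation ring with fraction field $L$ and residue field $\kappa$, and let $\XX$ be a proper $A$-scheme. The reduction map $\XX(L)=\XX(A)\to\XX(\kappa)$ sends $R$-equivalent points to $R$-equivalent points.
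\end{proposition}

Every discrete valuation ring of characteristic zero is excellent.

\begin{proposition}\label{prop: specialization}
Let $X$ be a geometrically integral projective variety of dimension $n$ over $K=\C(\tau)$. Let $\nu\colon K(X)^*\to\ZZ$ be a valuation that is trivial on $\C$ and satisfies $\nu(\tau)=1$. Assume that its residue field $\kappa$ is the function field of an $R$-incompressible complex variety of dimension $n$. Then $X_{\overline K}$ is $R$-incompressible.
\end{proposition}

\begin{proof}
We first choose a model over $A=\C[\tau]_{(\tau)}$. Embed $X$ in $\PP^N_K$. Choose $g_1,\ldots,g_q$ in the valuation ring of $\nu$ whose residues generate $\kappa$. Let $\XX\subset\PP^N_A\times_A\PP^q_A$ be the closure of the graph of $(1:g_1:\cdots:g_q)$. By Proposition \ref{prop: basic}(a), we may replace $X$ by $\XX_K$.

The special fibre $\XX_0$ has dimension $n$, and the centre of $\nu$ on $\XX$ has residue field $\kappa$. So this centre is the generic point of an irreducible component $E$ of $\XX_0$. With its reduced structure, $E$ is $R$-incompressible.

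Let $x\in X(\overline K(X))$ be $R$-equivalent to the tautological point. The links are defined over $L=K'(X)$ for a finite extension $K'/K$. By Cohen's theorem, the completion of $K(X)$ is $\kappa((\tau))$, with a coefficient field containing $\C$. Embed $K'$ in $\C((\tau^{1/e}))$ over $K$, for some $e$. Since $L=K'\otimes_KK(X)$ is a field, we obtain an embedding $L\subset\kappa((\tau^{1/e}))$. Thus $\nu$ extends to a discrete valuation of $L$ with the same residue field $\kappa$.

The tautological point reduces to $\eta_E$. By Proposition \ref{prop: R}, the reduction $\bar x$ of $x$ is joined to $\eta_E$ by links on $\XX_0$ over $\kappa$. A link that starts at a dominant point of $E$ sends the generic point of $\PP^1_\kappa$ to the generic point of $E$, and hence factors through $E$. By induction, all the links lie on $E$ and all their end points are dominant. In particular, $\bar x$ is a dominant point of $E$.

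Suppose that $x$ is not dominant. Then the closure of its image in $\XX$ is flat over $A$ of relative dimension less than $n$. It cannot contain the generic point of $E$, which is a contradiction.
\end{proof}

\section{Invariant cycles on chain hypersurfaces}

\subsection{Chain hypersurfaces}
In this section we use the following notation.
\begin{itemize}
\item We fix $r\geq2$ and define
\[
P_1=w^m+y^a,\qquad P_2=P_1+x_2^2,\qquad P_j=P_{j-1}+x_{j-1}x_j^2\quad(3\leq j\leq r).
\]
\item $U_j\subset\A^{j+1}_\C$ is the hypersurface $P_j=1$. It has dimension $j$, and $U_{j-1}\subset U_j$ is the zero scheme of $x_j$.
\item $G=\mu_{2^{r-1}}$ acts trivially on $w$ and $y$, and by
\[
\zeta\cdot x_i=\zeta^{e_i}x_i,\qquad e_i=(-1)^i2^{r-i}.
\]
\end{itemize}

\begin{proposition}\label{prop: chain}
Let $2\leq j\leq r$.
\begin{itemize}
\item[(a)] $U_j$ is smooth and irreducible, and $H_{j-1}(U_j)=0$.
\item[(b)] $G$ preserves $U_j$. Some element of $G$ acts on $U_j$ as the involution $\sigma_j$ that changes the sign of $x_j$ and fixes the other coordinates.
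\end{itemize}
\end{proposition}

\begin{proof}
\begin{itemize}
\item[(a)] The polynomial $P_j$ is weighted homogeneous with positive weights. We claim that the origin is its only critical point. This is clear for $j=2$. For $j\geq3$, the derivative in $x_j$ gives $x_{j-1}x_j=0$. If $x_{j-1}=0$, the derivative in $x_{j-1}$ gives $x_j^2=0$. So $x_j=0$ in either case, and the claim follows by induction. By \cite[Theorem 6.5 and Lemma 9.4]{Mil68}, $U_j$ has the homotopy type of a bouquet of $j$-spheres.
\item[(b)] We have $2e_2=2^{r-1}$ and $e_{i-1}+2e_i=0$, so every monomial of $P_j$ is invariant. A root of unity of order $2^{r-j+1}$ acts on $U_j$ as $\sigma_j$. \qedhere
\end{itemize}
\end{proof}

\subsection{Descent to a fixed divisor}
Fix $j\geq2$, and write $U=U_j$, $U'=U_{j-1}$ and $\sigma=\sigma_j$. The involution $\sigma$ acts diagonally on $U\times U$. Let $\xi_1$ and $\xi_2$ be the pullbacks of $x_j$ under the two projections.

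Let $W$ be a $j$-cycle on $U\times U$ with no component in $U'\times U$. Then $\dv(\xi_1|_W)$ is a $(j-1)$-cycle on $U'\times U$. We let $\partial W$ be the sum of its components that lie in $U'\times U'$, counted with their multiplicities. For example, $\partial\Delta_U=\Delta_{U'}$.

\begin{proposition}\label{prop: descent}
For any $\alpha',\beta'\in H^{j-1}_c(U')$, there are $\alpha,\beta\in H^j_c(U)$ with the following properties.
\begin{itemize}
\item[(a)] If $W$ is a $j$-cycle supported on $(U'\times U)\cup(U\times U')$, then $\langle W,\alpha\times\beta\rangle=0$.
\item[(b)] If $W$ is a $\sigma$-invariant $j$-cycle with no component in $U'\times U$, then
\[
\langle W,\alpha\times\beta\rangle=\langle\partial W,\alpha'\times\beta'\rangle.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $B$ be the real projective plane, so that $H^*(B)=\FF_2[\theta]/(\theta^3)$. For a space $M$ with an involution, put $M_B=(M\times S^2)/(\ZZ/2)$, using the antipodal map on $S^2$. This is a bundle over $B$ with fibre $M$. The inclusion $i\colon U'_B=U'\times B\to U_B$ has real codimension two. Its normal bundle is twice the tautological line bundle of $B$, so its Euler class is $\theta^2$.

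Consider $i_*(\alpha'\times1)\in H^{j+1}_c(U_B)$. Its pullback to the double cover $U\times S^2$ comes from the Gysin image of $\alpha'$ in $H^{j+1}_c(U)$. This group is isomorphic to $H_{j-1}(U)$, which is zero by Proposition \ref{prop: chain}(a). The transfer sequence
\[
H^j_c(U_B)\xrightarrow{\ \theta\ }H^{j+1}_c(U_B)\longrightarrow H^{j+1}_c(U\times S^2)
\]
is exact. Hence there are $\tilde\alpha,\tilde\beta\in H^j_c(U_B)$ such that
\begin{equation}\label{eq: lift}
\theta\tilde\alpha=i_*(\alpha'\times1),\qquad\theta\tilde\beta=i_*(\beta'\times1).
\end{equation}
Let $\alpha$ and $\beta$ be their restrictions to a fibre $U$.

\begin{itemize}
\item[(a)] Restricting \eqref{eq: lift} to $U'\times B$ gives $\theta\cdot i^*\tilde\alpha=\alpha'\times\theta^2$. Comparing the coefficients of $\theta$ in the K\"unneth decomposition, we get $\alpha|_{U'}=0$. Likewise $\beta|_{U'}=0$. The assertion follows.

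\item[(b)] We have $(U\times U)_B=U_B\times_BU_B$. The class $\gamma=\pr_1^*\tilde\alpha\cup\pr_2^*\tilde\beta$ has compact support. Since $W$ is invariant, it defines a Borel--Moore class $[W_B]$ of degree $2j+2$. The class $\theta^2$ is dual to a point of $B$, so
\[
\langle W,\alpha\times\beta\rangle=\langle[W_B],\theta^2\gamma\rangle.
\]
Let $\iota\colon U'\times U'\times B\to(U\times U)_B$ be the inclusion. Its Thom class is the product of the two pullbacks of the Thom class of $i$. Hence \eqref{eq: lift} gives $\theta^2\gamma=\iota_*(\alpha'\times\beta'\times1)$, and
\begin{equation}\label{eq: pairing}
\langle W,\alpha\times\beta\rangle=\langle\iota^![W_B],\alpha'\times\beta'\times1\rangle.
\end{equation}

We compute the Gysin pullback $\iota^!$ in two steps, using Lemma \ref{lem: gysin} first for $\xi_1$ and then for $\xi_2$. Write $\dv(\xi_1|_W)=\partial W+W'$. Both summands are $\sigma$-invariant, and $W'$ has no component in $U'\times U'$. The first step gives $[(\partial W)_B]+[W'_B]$. The second gives
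\[
\iota^![W_B]=[\partial W]\times[\mathrm{pt}]+[\dv(\xi_2|_{W'})]\times[B].
\]
The last term pairs to zero with $\alpha'\times\beta'\times1$. Substituting in \eqref{eq: pairing} proves the formula. \qedhere
\end{itemize}
\end{proof}

\begin{theorem}\label{thm: invariant}
The diagonal of $U_r$ is not rationally equivalent to a $G$-invariant degenerate cycle.
\end{theorem}

\begin{proof}
For $1\leq j\leq r$, we construct $\alpha_j,\beta_j\in H^j_c(U_j)$ such that
\begin{itemize}
\item[(i)] $\langle\Delta_{U_j},\alpha_j\times\beta_j\rangle=1$;
\item[(ii)] $\langle W,\alpha_j\times\beta_j\rangle=0$ for every $G$-invariant degenerate $j$-cycle $W$ on $U_j\times U_j$.
\end{itemize}
The case $j=r$ proves the theorem.

The curve $U_1$ has positive genus, so there are $\alpha_1,\beta_1$ with nonzero cup product. A degenerate $1$-cycle is a sum of fibres of the two projections, so (ii) holds as well.

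For $j\geq2$, apply Proposition \ref{prop: descent} to $\alpha_{j-1}$ and $\beta_{j-1}$, and call the resulting classes $\alpha_j$ and $\beta_j$. Property (i) follows from $\partial\Delta_{U_j}=\Delta_{U_{j-1}}$.

Let $W$ be as in (ii). The components of $W$ that lie in $U_{j-1}\times U_j$ or in $U_j\times U_{j-1}$ form a $G$-invariant cycle, which contributes zero by Proposition \ref{prop: descent}(a). So we may assume that there are none. By Proposition \ref{prop: chain}(b), $W$ is $\sigma_j$-invariant. Therefore
\[
\langle W,\alpha_j\times\beta_j\rangle=\langle\partial W,\alpha_{j-1}\times\beta_{j-1}\rangle.
\]

The cycle $\partial W$ is $G$-invariant, because $\xi_1$ is an eigenfunction of $G$ and $U_{j-1}\times U_{j-1}$ is $G$-stable. It is also degenerate. Indeed, each component of $W$ is mapped by one of the projections into an irreducible closed subset $D\subsetneq U_j$. This subset is not contained in $U_{j-1}$, so $\dim(D\cap U_{j-1})\leq j-2$. Thus (ii) for $j-1$ implies (ii) for $j$.
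\end{proof}

\subsection{The twisted form}
For a field $F\supset\C$ and $t\in F^*$, let $U^t\subset\A^{r+1}_F$ be the hypersurface
\begin{equation}\label{eq: twisted}
w^m+y^a+tx_2^2+x_2x_3^2+\cdots+x_{r-1}x_r^2=1.
\end{equation}

\begin{proposition}\label{prop: twisted}
\begin{itemize}
\item[(a)] $U^t$ is geometrically integral.
\item[(b)] For $F=\C((t))$, the diagonal of $U^t$ is not rationally equivalent to a degenerate cycle.
\item[(c)] Let $\Gamma$ be a smooth projective complex curve of positive genus, and let $t\in F=\C(\Gamma)$ have a simple zero. Then every proper model over $\C$ of the field $F(U^t)$ is $R$-incompressible.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\pi$ satisfy $\pi^{2^{r-1}}=t$. The substitution $x_i'=\pi^{e_i}x_i$ identifies $U^t$ with $U_r$ over $F(\pi)$.
\begin{itemize}
\item[(a)] This follows from Proposition \ref{prop: chain}(a).

\item[(b)] Suppose that the diagonal is rationally equivalent to a degenerate cycle $W$. Pull $W$ back to $\C((\pi))$. The result is invariant under the Galois group $G$, where $\zeta$ sends $\pi$ to $\zeta\pi$ and $x_i'$ to $\zeta^{e_i}x_i'$. This action extends to
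\[
U_r\times U_r\times\Spec\C[[\pi]],
\]
and on the closed fibre it is the diagonal action of $G$.

Let $W_0$ be obtained by taking the closure of the pulled-back cycle and intersecting with $\pi=0$. Then $W_0$ is $G$-invariant. It is degenerate, because the closure of a subset of dimension less than $r$ has a closed fibre of dimension less than $r$. Specialization preserves rational equivalence \cite[\S20.3]{Ful98}, so $W_0$ is rationally equivalent to $\Delta_{U_r}$. This contradicts Theorem \ref{thm: invariant}.

\item[(c)] The completion of $F$ at the simple zero of $t$ is $\C((t))$. By (b) and base change, the diagonal of $U^t$ is not rationally equivalent over $F$ to a degenerate cycle. By Proposition \ref{prop: basic}(d), the projective closure of $U^t$ is $R$-incompressible over $F$. Now apply Proposition \ref{prop: basic}(a) and (c) to a projective model over $\C$ that maps to $\Gamma$. \qedhere
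\end{itemize}
\end{proof}

\section{Degeneration along a curve of positive genus}
In this section we use the following notation.
\begin{itemize}
\item $Y$ is a complex projective variety of dimension $n\geq3$, and $r=n-1$.
\item $\Gamma\subset Y$ is a curve that meets the smooth locus and whose normalization has positive genus.
\item $\OO$ is the local ring of $Y$ at the generic point of $\Gamma$. It is regular of dimension $r$, with residue field $F=\C(\Gamma)$.
\end{itemize}
Choose a regular system of parameters $y,x_2,\ldots,x_r$ of $\OO$, and give each a positive integral weight. By Lemma \ref{lem: weights}, every nonzero $f\in\OO$ then has a weighted order $\nu(f)\geq0$ and an initial form $\ini(f)\in F[y,x_2,\ldots,x_r]$.

\begin{definition}
A finite-dimensional $\C$-subspace $\Lambda\subset\OO$ \textbf{contains a chain along $\Gamma$} if $1\in\Lambda$ and, for some choice of parameters and weights, there are $f_1,\ldots,f_r\in\Lambda$ with
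\[
\ini(f_1)=y^a,\qquad\ini(f_2)=tx_2^2,\qquad\ini(f_j)=x_{j-1}x_j^2\quad(3\leq j\leq r).
\]
Here $t\in F$ is required to have a simple zero on the normalization of $\Gamma$.
\end{definition}

\begin{theorem}\label{thm: criterion}
Assume that $\Lambda$ contains a chain along $\Gamma$. For very general $f\in\Lambda$, the polynomial $w^m-f$ is irreducible over $\C(Y)$, and every proper model of $\C(Y)(f^{1/m})$ is $R$-incompressible.
\end{theorem}

\begin{proof}
The space $\Lambda$ contains $1$ and a nonconstant function. So a general $f\in\Lambda$ has a simple zero along some divisor of the smooth locus of $Y$. Then $w^m-f$ is irreducible by Eisenstein's criterion.

Choose a countable algebraically closed subfield $k_0\subset\C$ over which $Y$, a basis of $\Lambda$, and the functions $f_j$ are defined. For very general $f$, the coordinates of $f$ in this basis are algebraically independent over $k_0$. Fix such an $f$, put $K=\C(\tau)$, and set
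\[
f_\tau=1-\sum_{j=1}^r\tau^{-\nu(f_j)}f_j+\tau f\ \in\ \Lambda\otimes_\C K.
\]
The coordinates of $f_\tau$ are also algebraically independent over $k_0$. The fields $\C$ and $\overline K$ are algebraically closed of the same uncountable cardinality. Hence there is a $k_0$-isomorphism $\C\cong\overline K$ that takes $f$ to $f_\tau$. Let $X$ be a projective model over $K$ of $K(Y)(f_\tau^{1/m})$. The isomorphism shows that $X$ is geometrically integral, and that it is enough to prove that $X_{\overline K}$ is $R$-incompressible.

Extend $\nu$ to $K(Y)$ with $\nu(\tau)=1$, as in Lemma \ref{lem: weights}. The residue field is $F(\bar y,\bar x_2,\ldots,\bar x_r)$. Since $\nu(\tau f)>0$, the function $f_\tau$ has value zero and residue
\[
\bar f_\tau=1-\bar y^{\,a}-t\bar x_2^2-\bar x_2\bar x_3^2-\cdots-\bar x_{r-1}\bar x_r^2.
\]
The polynomial $w^m-\bar f_\tau$ defines the hypersurface \eqref{eq: twisted}, so it is irreducible by Proposition \ref{prop: twisted}(a). Therefore $\nu$ extends to $K(X)$ with value group $\ZZ$ and residue field $F(U^t)$. This field has transcendence degree $r+1=n$ over $\C$. The theorem now follows from Propositions \ref{prop: twisted}(c) and \ref{prop: specialization}.
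\end{proof}

\section{Application: Rationality of cyclic covers}
It remains to find chains of small degree. Both of our examples lie along a copy of the elliptic curve $u^2=s^3+1$, with $t=s$. The function $s$ has a simple zero at $(s,u)=(0,1)$.

\begin{proposition}\label{prop: examples}
The space of polynomials of degree at most $d$ on $\A^n$ contains a chain along a curve in each of the following cases.
\begin{itemize}
\item[(a)] $n\geq3$ and $d\geq\max\{5,2a\}$.
\item[(b)] $n\geq5$, $d\geq4$ and $m\geq3$.
\end{itemize}
\end{proposition}

\begin{proof}
In both cases we use the quadrics
\[
g=c-s^2,\qquad h=u^2-sc-1.
\]
\begin{itemize}
\item[(a)] Take coordinates $s,c,u,z_3,\ldots,z_r$ on $\A^n$. Let $\Gamma$ be defined by $g$, $h$ and all the $z_i$. These functions are regular parameters along $\Gamma$. Put $y=g$, $x_2=h$ and $x_i=z_i$ for $i\geq3$, all with weight one. Then
\[
f_1=g^a,\qquad f_2=sh^2,\qquad f_j=x_{j-1}x_j^2\quad(3\leq j\leq r)
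\]
have the required initial forms. Their degrees are $2a$, $5$, and at most $4$, respectively.

\item[(b)] Here $a=2$ and $r\geq4$. Take coordinates $s,c,u,v,z_3,z_5,\ldots,z_r$, where there is no $z_4$, and put $\ell=v-su$. Let $\Gamma$ be defined by $g$, $h$, $\ell$ and all the $z_i$. We use the parameters
\[
y=g,\qquad x_2=h,\qquad x_4=\ell,\qquad x_i=z_i\quad(i=3\text{ or }i\geq5).
\]
Give $g$ weight $5$, give $\ell$ weight $2$, and give the others weight $1$. Consider the identities
\begin{align*}
h'&:=uv-c^2-s=sh+u\ell-cg,\\
q&:=v^2-2suv+cu^2=\ell^2+u^2g.
\end{align*}
They show that $h'$ is a quadric with initial form $sx_2$, and that $q$ is a cubic with initial form $x_4^2$. Hence
\[
f_1=g^2,\quad f_2=hh',\quad f_3=hz_3^2,\quad f_4=z_3q,\quad f_j=x_{j-1}x_j^2\quad(5\leq j\leq r)
\]
have the required initial forms, and all have degree at most $4$. \qedhere
\end{itemize}
\end{proof}

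The next theorem contains Theorem \ref{thm: main} as the case $(Y,H)=(\PP^n,\OO(1))$.

\begin{theorem}\label{thm: covers}
Let $Y$ be a complex projective variety of dimension $n\geq3$. Let $H$ be a globally generated line bundle that defines a generically finite morphism. Let $m\geq2$ divide $d$, and let $X\to Y$ be the cyclic cover $w^m=f$ for a very general $f\in H^0(Y,H^{\otimes d})$. Assume one of the following.
\begin{itemize}
\item[(a)] $d\geq5$.
\item[(b)] $m=d=4$ and $n\geq5$.
\item[(c)] $d\geq3$, and the intersection of $n-1$ general members of $|H|$ has positive geometric genus.
\end{itemize}
Then $X$ is $R$-incompressible. In particular, it is not ruled, not retract rational, and not stably birational to a variety of smaller dimension.
\end{theorem}

\begin{proof}
By Theorem \ref{thm: criterion} and Proposition \ref{prop: basic}(b), it is enough to find $b_0\in H^0(Y,H)$ such that
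\[
\Lambda=b_0^{-d}\,H^0(Y,H^{\otimes d})
\]
contains a chain along a curve.

Assume (a) or (b). In case (a), if $m=2$ then $d$ is even, so $d\geq6=2a$. Thus Proposition \ref{prop: examples} applies in both cases. It gives a curve $\Gamma_0\subset\A^n$ and a point $p_0\in\Gamma_0$ at which $s$ has a simple zero.

Choose a general point $p\in Y$ and sections $b_0,\ldots,b_n$ of $H$ such that
\[
\psi=(b_1/b_0,\ldots,b_n/b_0)
\]
is \'etale at $p$ and $\psi(p)=p_0$. Let $\Gamma$ be the closure of the component of $\psi^{-1}(\Gamma_0)$ through $p$. It dominates $\Gamma_0$, so its normalization has positive genus. Since $\psi$ is \'etale at $p$, the parameters pull back to parameters along $\Gamma$, the initial forms are preserved, and $s\circ\psi$ has a simple zero at $p$. Polynomials of degree at most $d$ pull back to $\Lambda$. So $\Lambda$ contains a chain along $\Gamma$.

Assume (c). Let $b_0,\ldots,b_r$ be general sections of $H$, and put $\Gamma=\{b_1=\cdots=b_r=0\}$. By Bertini's theorem, $\Gamma$ is an irreducible curve, and
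\[
y=b_1/b_0,\qquad x_i=b_i/b_0\quad(2\leq i\leq r)
\]
are regular parameters along it. Choose another section $b$ such that $t=b/b_0$ has a simple zero at a smooth point of $\Gamma$. Since $a\leq3\leq d$, the functions $y^a$, $tx_2^2$ and $x_{j-1}x_j^2$ all belong to $\Lambda$.
\end{proof}

\begin{corollary}\label{cor: hypersurfaces}
A very general hypersurface of degree $d$ in $\PP^{n+1}_\C$ is $R$-incompressible, and hence not ruled, if $d\geq5$ and $n\geq3$, or if $d=4$ and $n\geq5$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm: covers}, there is an $R$-incompressible smooth hypersurface $\{w^d=f\}$. Let $f'$ be a form of degree $d$ in all $n+2$ variables, whose coefficients are algebraically independent over the field generated by those of $f$. In the family
\[
w^d-f+\tau f'=0,
\]
the special fibre defines a valuation to which Proposition \ref{prop: specialization} applies. So the geometric generic fibre is $R$-incompressible. Its coefficients are algebraically independent over $\Q$. An isomorphism $\overline{\C(\tau)}\cong\C$ therefore carries it to any given complex hypersurface with algebraically independent coefficients.
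\end{proof}

\section{Appendix}

\subsection{A lemma on Gysin maps}
We keep the notation $B$, $\theta$ and $M_B$ from the proof of Proposition \ref{prop: descent}. Let $W$ be an invariant $k$-cycle on a complex variety with an involution. Over a disc $D\subset B$, we have the class $[W]\times[D]$. These classes lie in the top Borel--Moore homology of their support and agree on overlaps. They therefore glue to a class $[W_B]$ of degree $2k+2$.

\begin{lemma}\label{lem: gysin}
Let $M$ be a smooth complex variety with an involution $\sigma$. Let $\xi$ be a regular function with $\sigma^*\xi=-\xi$ whose zero scheme is a smooth divisor $N$. Let $i\colon N_B\to M_B$ be the inclusion, and let $W$ be an invariant $k$-cycle on $M$.
\begin{itemize}
\item[(a)] If no component of $W$ lies in $N$, then $i^![W_B]=[\dv(\xi|_W)_B]$.
\item[(b)] If $W$ is supported on $N$, then $i^![W_B]=\theta^2\cap[W_B]$.
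\end{itemize}
\end{lemma}

\begin{proof}
Let $\lambda$ be the pullback to $M_B$ of the tautological real line bundle on $B$. The function $\xi$ defines a section of $\lambda\otimes\C$ that vanishes transversally along $N_B$. The map $i^!$ is the cap product with the resulting Thom class in $H^2(M_B,M_B\setminus N_B)$.
\begin{itemize}
\item[(a)] Both sides come from the Borel--Moore homology of $(|W|\cap N)_B$ in degree $2k$. This is the top degree, so the equality can be checked over a small disc in $B$. There the bundle is a product. The equality is then the compatibility of the cycle class with intersection by a Cartier divisor \cite[\S19.1]{Ful98}.
\item[(b)] The Thom class restricts on $N_B$ to the Euler class of $\lambda\oplus\lambda$, which is $\theta^2$. \qedhere
\end{itemize}
\end{proof}

\subsection{A lemma on weighted valuations}

\begin{lemma}\label{lem: weights}
Let $\OO$ be a regular local $\C$-algebra with residue field $F$ and regular system of parameters $y_1,\ldots,y_r$. Let $\omega_1,\ldots,\omega_r$ be positive integers.
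\begin{itemize}
\item[(a)] There is a valuation $\nu$, nonnegative on $\OO$ and trivial on $\C$, with $\nu(y_i)=\omega_i$ and with associated graded ring $F[y_1,\ldots,y_r]$. We write $\ini(f)$ for the class of $f\in\OO\setminus\{0\}$ in this ring.
\item[(b)] It extends to $\operatorname{Frac}(\OO)(\tau)$ with $\nu(\tau)=1$ and residue field $F(\bar y_1,\ldots,\bar y_r)$. Here the residues $\bar y_i$ of $y_i/\tau^{\omega_i}$ are algebraically independent over $F$. The residue of $\tau^{-\nu(f)}f$ is $\ini(f)(\bar y_1,\ldots,\bar y_r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify the completion of $\OO$ with $F[[y_1,\ldots,y_r]]$, using a coefficient field that contains $\C$. Let $\nu(f)$ be the least weight of a monomial occurring in $f$. All weights are positive, so an element of $\OO$ and the constant term of its expansion differ by terms of positive weight. This gives (a).

For (b), make the same definition on $F[[y_1,\ldots,y_r,\tau]]$, giving $\tau$ weight one. The residue field consists of the quotients of weighted homogeneous polynomials of equal weight in $F[y_1,\ldots,y_r,\tau]$. This is the field $F(\bar y_1,\ldots,\bar y_r)$.
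\end{proof}

\end{document}
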